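# Overhanging internal gravity waves: bores, solitary waves and periodic waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-layer irrotational Euler equations, with gravity and without surface tension, have smooth overhanging bores, solitary waves and periodic waves for every density ratio. The overhang can be arbitrarily long. We also determine exactly which upstream depths admit a monotone bore, and prove that this bore is unique. The waves are constructed as connecting orbits of prescribed energy, following Alessio, Montecchiari and Zuniga.

## 1. Introduction

### The equations

Two incompressible irrotational fluids of densities $\rho_1>\rho_2>0$ fill the channel $S=\mathbb R\times(0,1)$, the heavier one next to the bottom. Scale the densities so that $\sqrt{\rho_1}=s$ and $\sqrt{\rho_2}=t=1-s$, and put $\delta=s-t=\rho_1-\rho_2$.

In the reference flow both layers have speed 1, the interface has height $\lambda\in(0,1)$, and the Froude number is $F$. Set
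$$G=\delta/F^2,\qquad a=s\lambda,\qquad b=t(1-\lambda),\qquad y_0=\lambda+\frac{\delta}{2G},\qquad Q(y)=2G(y_0-y).$$
Let $u$ be the stream function multiplied by $\sqrt\rho$, negative in the heavy fluid. The steady Euler equations are (see [9])
$$\Delta u=0\ \text{ in }\{u\ne0\},\qquad |\nabla u^-|^2-|\nabla u^+|^2=Q\ \text{ on }\Gamma=\{u=0\},\qquad u|_{y=0}=-a,\quad u|_{y=1}=b. \tag{1}$$

A *wave* is a continuous solution such that $\Gamma$ is a single smooth embedded curve running from $x=-\infty$ to $x=+\infty$, and $u$ is smooth on each closed layer with bounded, nowhere vanishing gradient. It *overhangs* on an interval $I$ if every vertical line over $I$ meets, going upwards, heavy, light, heavy and light fluid.

Let $v_h(y)$ be the piecewise linear function with values $-a,0,b$ at $y=0,h,1$. A wave *tends to $v_h$* at one end if there $\Gamma$ is a graph tending to $y=h$ and, in each layer, $\nabla u$ tends uniformly to the gradient of $v_h$ in that layer.

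A *solitary wave* is a non-flat wave tending to $v_\lambda$ at both ends. A *bore* tends to $v_\lambda$ at $-\infty$ and to a different $v_h$ at $+\infty$. It is classical that this forces $G=1$ and $h=s$ [8, Lemma 5.5]. A bore is *monotone* if $u_x$ does not change sign.

### What was known

Overhanging interfacial waves have been computed for more than forty years: periodic waves by Holyer [13] and Meiron–Saffman [16], solitary waves by Pullin–Grimshaw [17], and bores by Dias–Vanden-Broeck [12]. Turner–Vanden-Broeck [18] computed solitary waves that broaden into bores.

Amick and Turner [5] constructed a global branch of solitary waves whose interfaces are graphs, and obtained only alternatives for its limiting behaviour. They also constructed small bores [6]. Chen, Walsh and Wheeler [8] constructed global curves of monotone bores, again graphs.

The strongest result I know is in Chen–Walsh–Wheeler [9]: the maximal slope tends to infinity along their curve of elevation bores. They point out that this does not produce an overhanging bore, and leave that regime open.

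Overhanging gravity waves are known in a different problem, one fluid with constant vorticity. See Hur–Wheeler [14] and Dávila–del Pino–Musso–Wheeler [10] for weak gravity, and Cadiot–Haziot [7] for a computer-assisted proof at specific parameters.

### What is new

**Theorem A.** Let $\rho_1>\rho_2>0$ and $G=1$. There is $\lambda_c\in(0,s-\frac12)$, given by the algebraic condition in Lemma 1, with the following properties.

1. For $\lambda\in(0,1)\setminus\{s\}$, a monotone bore exists if and only if $\lambda>\lambda_c$. It is unique up to translation. Its interface is a graph $x=\xi_\lambda(y)$ over the open interval between $\lambda$ and $s$.
2. There are heights $\lambda_c<h_1^c<y_c<h_2^c<s$ such that, whenever $h_1^c<y_1<y_c<y_2<h_2^c$,
$$\xi_\lambda(y_1)-\xi_\lambda(y_2)\to+\infty\qquad\text{as }\lambda\downarrow\lambda_c .$$
For $\lambda$ near $\lambda_c$, the bore overhangs on $(\xi_\lambda(y_2),\xi_\lambda(y_1))$.

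The next theorem involves the conserved flow force, normalized in (8).

**Theorem B.** Let $\lambda\in(\lambda_c,1)\setminus\{s\}$. There is $\varepsilon>0$ such that for every $(G,c)\in[1,1+\varepsilon]\times[0,\varepsilon]$ other than $(1,0)$, problem (1) has a wave with flow force $c$, symmetric about a vertical line. It is solitary if $c=0$ and periodic if $c>0$. As $(G,c)\to(1,0)$, translates of these waves converge locally uniformly to the bore of Theorem A.

**Corollary.** For every $\rho_1>\rho_2>0$ and every $L>0$, there are a bore, a solitary wave and a periodic wave that overhang on an interval of length $L$.

Indeed, for $\lambda$ near $\lambda_c$ the bore satisfies $u(x,y_1)>0>u(x,y_2)$ on a compact interval of length $L$. These inequalities persist for the waves of Theorem B.

I do not claim that the waves of Theorem B lie on the branches that bifurcate from flat flows.

### The method

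Alessio, Montecchiari and Zuniga [2], building on [1], find orbits of $\ddot q=\nabla V(q)$ with prescribed energy as follows. They minimize $\int\frac12|\dot q|^2+V(q)-c$ among paths in $\{V\ge c\}$ joining two separated parts of $\{V\le c\}$. They then reflect the minimizer at its contact times. Zero, one or two contacts give a heteroclinic, homoclinic or periodic orbit.

We take $x$ as time and $u(x)=u(x,\cdot)$ as the state. The energy becomes the flow force, and the three types become bores, solitary waves and periodic waves. Our potential is discontinuous, so the reflection and the regularity of the interface need new arguments. The overhang comes from a third well of the potential. It represents a flow with two stagnant layers, heavy above light, and it reaches the level of the other two wells at $\lambda=\lambda_c$.

Throughout, $\|\cdot\|$ is the norm of $L^2(0,1)$, and $H^1_{\rm loc}$ refers to bounded parts of $S$, up to the walls.

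## 2. The potential

Let $\mathcal X=\{v\in H^1(0,1):v(0)=-a,\ v(1)=b\}$. A *phase function* for $v$ is a measurable $\chi$ with $1_{v<0}\le\chi\le1_{v\le0}$. Let $\chi_v$ be the one that equals $1_{Q<0}$ on $\{v=0\}$. It minimizes $Q\chi$ pointwise, and
$$Q\chi_v=Q^+1_{v<0}+Q^-1_{v>0}-Q^- .$$
Define
$$V(v)=V_G(v)=\int_0^1(v'^2+Q\chi_v)\,dy-\int_0^1(v_\lambda'^2+Q\chi_{v_\lambda})\,dy,$$
with $V=+\infty$ on $L^2\setminus\mathcal X$. Then $V$ is lower semicontinuous on $L^2$ and has compact sublevel sets. Since $Q=\delta-2G(y-\lambda)$ and $0\le2\int(y-\lambda)(\chi-1_{y<\lambda})\le1$,
$$V_1-(G-1)\le V_G\le V_1\qquad(G\ge1). \tag{2}$$

For $0<h_1\le h_2<1$, let $v_{h_1,h_2}\in\mathcal X$ vanish on $[h_1,h_2]$ and be linear on the two remaining intervals. Put $U(h_1,h_2)=V(v_{h_1,h_2})$. If $h_1,h_2$ are the first and last zeros of $v\in\mathcal X$, then orthogonality and $Q\chi_v\ge-Q^-$ give
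$$V(v)\ge U(h_1,h_2)+\|v'-v'_{h_1,h_2}\|^2. \tag{3}$$
Direct calculation gives $U=A_1(h_1)+A_2(h_2)-A_1(\lambda)-A_2(\lambda)$, where
$$A_1(h)=\frac{a^2}h-G(y_0-h)_+^2,\qquad A_2(h)=\frac{b^2}{1-h}-G(h-y_0)_+^2 .$$
On the diagonal,
$$W(h):=U(h,h)=(h-\lambda)^2\Big[\frac{(h-s)^2}{h(1-h)}+1-G\Big]. \tag{4}$$
The flat profile $v_h$ solves (1) exactly when $W'(h)=0$.

**Lemma 1.** Let $G=1$, and let $\mathcal B$ be the set of $\lambda\in(0,1)$ for which $U(h_1,h_2)\le0$ for some $h_1<h_2$. Then $\mathcal B=(0,\lambda_c]$ with $0<\lambda_c<s-\frac12$. For $\lambda\in\mathcal B$ one can take $\lambda<h_1<h_2<s$. At $\lambda=\lambda_c$ we have $U\ge0$, with exactly one zero $(h_1^c,h_2^c)$ off the diagonal, and $h_1^c<y_c<h_2^c$ for $y_c=\lambda_c+\delta/2$.

*Proof.* Let $\lambda\in\mathcal B$. Since $W\ge0$, and $U\to\infty$ as $h_1\to0$ or $h_2\to1$, the minimum of $U$ is attained at a point with $h_1<h_2$. Put $k_1=a/h_1$ and $k_2=b/(1-h_2)$. The critical point equations are
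$$k_1^2=2(y_0-h_1),\qquad k_2^2=2(h_2-y_0).$$
Hence $h_1<y_0<h_2$, and
$$W'(h_1)=A_2'(h_1)>0>A_1'(h_2)=W'(h_2).$$
The function $W$ is the product of the convex functions $(h-\lambda)^2/h$ and $(h-s)^2/(1-h)$. It therefore decreases to the left of both $\lambda,s$ and increases to the right of both. So $h_1,h_2$ lie strictly between $\lambda$ and $s$.

Put $\ell=h_2-h_1$ and $m=y_0-(h_1+h_2)/2$, so that $|m|\le\ell/2$. For $G=1$ we have $y_0=\frac12+a-b$ and $A_1(\lambda)+A_2(\lambda)=a+b-\frac14$. Thus
$$m=h_1(k_1-\tfrac12)-(1-h_2)(k_2-\tfrac12),$$
$$U=h_1(k_1-\tfrac12)^2+(1-h_2)(k_2-\tfrac12)^2+\tfrac\ell4-\tfrac{\ell^2}2-2m^2 .$$
Lagrange's identity turns this into
$$U=\frac{h_1(1-h_2)}{1-\ell}(k_1+k_2-1)^2+(1-2\ell)\Big(\frac\ell4-\frac{m^2}{1-\ell}\Big).$$
The right side is positive if $0<\ell<\frac12$. Hence $\ell\ge\frac12$, which forces $\lambda<s-\frac12$.

Now $k_1^2+k_2^2=2\ell\ge1$ gives $k_1+k_2>1$, and $h_1>\lambda$ gives $k_1<s$. Differentiating at fixed $(h_1,h_2)$,
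$$\partial_\lambda U=2sk_1-2tk_2-k_1^2+k_2^2-\delta=(k_2-t)^2-(s-k_1)^2>0 .$$
So $\mathcal B$ contains a left neighbourhood of each of its points. It is closed in $(0,1)$ because $\ell\ge\frac12$. It is nonempty because $U(\sqrt\lambda,s)\to-\delta^2/4$ as $\lambda\to0$. Hence $\mathcal B=(0,\lambda_c]$.

By continuity from the right, $U\ge0$ at $\lambda_c$. The sign of $A_1'$ is that of the unimodal function $2h^2(y_0-h)_+-a^2$, so $A_1$ has at most one local minimum. The same holds for $A_2$. Thus the off-diagonal zero is unique. ∎

## 3. Regularity of weak solutions

In this section $Q$ is any affine function. A function $u$ that is locally $H^1$ in a planar domain is a *weak solution* if, for some phase function $\chi$,
$$\int\nabla u\cdot\nabla(\zeta u)=0,\qquad \int|\nabla u|^2\operatorname{div}Y-2\nabla u\cdot DY\,\nabla u+\chi\operatorname{div}(QY)=0 \tag{5}$$
for all test functions $\zeta$ and test vector fields $Y$.

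A zero of $u$ is *regular* if near it the zero set is a smooth curve across which $u$ changes sign, $u$ is smooth on each closed side with nonzero gradient, and the jump condition in (1) holds.

**Lemma 2.** A weak solution is continuous, and harmonic where it is nonzero. On discs of radius $r\le1$,
$$\operatorname{osc}_{B_{r/2}}u+r^{1/2}\|\nabla u\|_{L^4(B_{r/2})}\le C\big(\|\nabla u\|_{L^2(B_r)}+r\big),$$
where $C$ depends only on $\|Q\|_{C^1}$.

*Proof.* The symmetric trace-free tensor $T=2\nabla u\otimes\nabla u-|\nabla u|^2I$ satisfies $\operatorname{div}T=\nabla(Q\chi)-\chi\nabla Q$. This is a Cauchy–Riemann system with right side in $H^{-1}$. So $T_{11}-iT_{12}$ is a controlled $L^2$ function plus a holomorphic one, and
$$\|T\|_{L^2(B_{1/2})}\le C(\|T\|_{L^1(B_1)}+1).$$
Since $|T|=\sqrt2|\nabla u|^2$, scaling and Morrey's inequality give the estimate. Taking $\zeta=\varphi/u$ in (5), by approximation, gives harmonicity in $\{u\neq0\}$. ∎

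For a unit vector $e$, write $\Psi_{\alpha,\beta,e}(X)=\alpha(X\cdot e)^+-\beta(X\cdot e)^-$. The next lemma requires neither minimality nor a sign of $Q$. Its proof follows the excess-decay scheme of De Giorgi and Allard. The limiting transmission problem is the one in [11].

**Lemma 3.** Given $M>1$, there are $\epsilon_0,\gamma,C>0$ with the following property. Let $u$ be a weak solution in $B_1$, let $\alpha,\beta\in[1/M,M]$, and suppose
$$\|u-\Psi_{\alpha,\beta,e}\|_{H^1(B_1)}+\|Q-(\beta^2-\alpha^2)\|_{C^1(B_1)}\le\epsilon_0 .$$
Then the zeros in $B_{1/2}$ are regular and form a graph over $e^\perp$. The graph, and $u$ on each side of it, have $C^{1,\gamma}$ norm at most $C$.

*Proof.* Suppose first that $u(0)=0$ and $\beta^2-\alpha^2=Q(0)$, with $\alpha,\beta\in[1/(2M),2M]$. Define
$$\phi=u^+/\alpha-u^-/\beta,\qquad E=\int_{B_1}|\nabla\phi-e|^2+|\nabla Q|^{1/2}.$$

*Claim.* There is $\theta\in(0,\frac1{16}]$ such that, if $E$ is small, then $u(\theta\,\cdot)/\theta$ has excess at most $E/2$ with respect to some $(\alpha',\beta',e')$. These parameters are within $C\sqrt E$ of $(\alpha,\beta,e)$ and satisfy $\beta'^2-\alpha'^2=Q(0)$.

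It suffices to prove this along a subsequence of any sequence with $E=\epsilon^2\to0$, with $\theta$ and $C$ depending only on $M$. We omit the index, rotate so that $e=(0,1)$, and assume that $\alpha,\beta$ converge. By Lemma 2, $\phi\to y$ uniformly on $B_{1/2}$. Write $\phi=z+w$, where $w$ has mean zero and $z-y$ is a constant. This constant tends to zero.

Put $\sigma=\alpha^2+(\beta^2-\alpha^2)\chi$. Then $|\nabla u|^2=\sigma|\nabla\phi|^2$ and $\sigma\partial_y(\phi\eta)=\partial_y(\sigma\phi\eta)$. Using $|\nabla Q|\le\epsilon^4$ and $Y=(0,\zeta)$, the two identities (5) become
$$\int\sigma\nabla w\cdot\nabla(\phi\eta)=0,\qquad \int\sigma\big[|\nabla w|^2\zeta_y-2(1+w_y)\nabla w\cdot\nabla\zeta\big]=O(\epsilon^4). \tag{6}$$
Add twice the first to the second, with $\zeta=z\eta$:
$$\int\sigma\big[\eta(3w_x^2+w_y^2)+2(w-zw_y)\nabla w\cdot\nabla\eta+z\eta_y|\nabla w|^2\big]=O(\epsilon^4). \tag{7}$$

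Let $\hat w$ be a weak $H^1$ limit of $w/\epsilon$. By (6), $\operatorname{div}(\hat\sigma\nabla\hat w)=0$ in $B_{1/2}$, where $\hat\sigma=\lim\alpha^2$ for $y>0$ and $\hat\sigma=\lim\beta^2$ for $y<0$. By reflection, $\hat w$ is smooth up to $y=0$ from each side. Hence
$$\nabla\hat w=(q_1,\,q_2/\hat\sigma)+O(|X|)$$
for constants $q_1,q_2$, with bounds depending only on $M$.

Away from $y=0$ the functions $w$ are eventually harmonic, so the convergence is strong there. Divide (7) by $\epsilon^2$. The terms containing $z$ converge to the corresponding terms for $\hat w$, because $z$ is small near $y=0$. The term $w\nabla w$ converges as well.

The limit $\hat w$ itself satisfies (7) with $z=y$ and right side zero. To see this, test its equation with $2\hat w\eta$, and add Rellich's identity for the field $(0,y\eta)$ on each half-disc. Consequently
$$\epsilon^{-2}\int\sigma\eta(3w_x^2+w_y^2)\to\int\hat\sigma\eta(3\hat w_x^2+\hat w_y^2),$$
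and $\nabla w/\epsilon\to\nabla\hat w$ strongly in $L^2(B_{1/4})$.

Choose $\alpha'^2=\alpha^2+2\epsilon q_2$ and $\beta'^2=\beta^2+2\epsilon q_2$, and let $e'$ be parallel to $(\epsilon q_1,1)$. The corresponding $\phi'$ satisfies
$$\epsilon^{-1}(\nabla\phi'-e')\to\nabla\hat w-(q_1,q_2/\hat\sigma)\quad\text{in }L^2(B_{1/4}).$$
The new excess is therefore at most $(C\theta^2+\theta^{1/2}+o(1))E$. This proves the claim.

Now assume the hypotheses of the lemma. We iterate the claim at each zero $Z\in B_{3/4}$, starting on $B_{1/4}(Z)$ with $\beta$ slightly adjusted. The parameters converge to some $(\alpha_Z,\beta_Z,e_Z)$ close to $(\alpha,\beta,e)$, with $\beta_Z^2-\alpha_Z^2=Q(Z)$. The mean of $|\nabla\phi_Z-e_Z|^2$ on $B_r(Z)$ decays like a power of $r$. Interpolation with the $L^4$ bound of Lemma 2, followed by Morrey's inequality in $W^{1,3}$, gives
$$|\phi_Z(X)-e_Z\cdot(X-Z)|\le o(1)\,|X-Z|^{1+\gamma},$$
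where $o(1)\to0$ as $\epsilon_0\to0$.

Since $u$ is also uniformly close to $\Psi_{\alpha,\beta,e}$, the zero set is a $C^{1,\gamma}$ graph. Boundary Schauder estimates give the bounds on $u$. Its one-sided gradients at $Z$ are $\alpha_Ze_Z$ and $\beta_Ze_Z$. Smoothness follows by the usual partial hodograph transform and elliptic bootstrapping [15]. ∎

**Corollary 4.** Let $u_n$ be weak solutions in $S$ with wall values $-a,b$ and with $G_n\to G$. Suppose $u_n\to u$ in $H^1_{\rm loc}$, and all zeros of $u$ are regular. Then, on any bounded part of $S$, all zeros of $u_n$ are regular for large $n$, the zero sets converge as $C^1$ curves, and the gradients converge uniformly layer by layer.

*Proof.* By Lemma 2 the convergence is locally uniform in $S$. Lemma 2 and Poincaré's inequality also give, for small $y$,
$$|u_n(x,y)+a|\le C\big(\|\nabla u_n\|_{L^2(S\cap B_{3y}(x,0))}+y\big),$$
and similarly at the top. So zeros do not approach the walls. Apply Lemma 3 on small discs centred at the zeros of $u$, and estimates for harmonic functions elsewhere. ∎

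## 4. Minimization at prescribed flow force

Fix $\lambda\in(\lambda_c,1)\setminus\{s\}$ and write $v_-=v_\lambda$, $v_+=v_s$. By (3), (4) and Lemma 1, $V_1\ge0$. Moreover, $V_1(v)\to0$ forces $v$ to approach $\{v_-,v_+\}$ in $H^1$.

Let $N_\pm$ be the closed $L^2$ balls about $v_\pm$ of radius $r_0=\|v_+-v_-\|/3$. Let $\mathcal A$ consist of the $u\in H^1_{\rm loc}$ with wall values $-a,b$ such that $u(x)\in N_\pm$ for all large $\pm x$. For $p=(G,c)$ with $G\ge1$ and $c\ge0$, set
$$J_p(u;I)=\int_I\|u_x\|^2+\big(V_G(u(x))-c\big)_+\,dx,\qquad J_p(u)=J_p(u;\mathbb R).$$
The positive part replaces the constraint $V\ge c$ of [2], which is not weakly closed here. Write $J_0$ for $J_{(1,0)}$. By (2),
$$J_p(u;I)\le J_0(u;I)\le J_p(u;I)+(G-1+c)|I| .$$

The properties of $V_1$ have the following consequence.

**(C)** For each $\eta>0$ there is $\kappa(\eta)>0$ such that, if $|I|=2$ and $J_0(u;I)\le\kappa(\eta)$, then for one choice of sign
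$$\sup_I\|u(x)-v_\pm\|+\|u-v_\pm\|_{H^1(I\times(0,1))}\le\eta.$$

Indeed, as $J_0(u;I)\to0$, both $\int_I\|u_x\|^2$ and $\int_I\operatorname{dist}_{H^1}(u(x),\{v_\pm\})^2$ tend to zero.

From now on assume $G-1+c\le\kappa(r_0)/4$. Applying (C) to constant paths shows that $\{V_G\le c\}=K_-\cup K_+$, where $K_\pm$ is compact and $v_\pm\in K_\pm\subset N_\pm$. This is the separation hypothesis of [2].

**Lemma 5.** Let $p_n\to p$ and $u_n\in\mathcal A$, with $J_{p_n}(u_n)$ bounded. After translations, a subsequence converges weakly in $H^1_{\rm loc}$ to some $u\in\mathcal A$. For every interval $I$, $J_p(u;I)\le\liminf J_{p_n}(u_n;I)$.

*Proof.* The number of integers $k$ with $J_{p_n}(u_n;[k-1,k+1])>\kappa(r_0)/2$ is bounded. Along a subsequence, these integers form finitely many clusters of bounded diameter whose mutual distances tend to infinity. By (C), on each complementary interval the path stays in $N_-$ or stays in $N_+$. Some cluster has $N_-$ on its left and $N_+$ on its right. Translate it to the origin. Any weak limit then belongs to $\mathcal A$. The inequality follows from lower semicontinuity and Fatou's lemma. ∎

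In particular, $J_p$ has a minimizer $u$ in $\mathcal A$. Its contact times are
$$x_-=\sup\{x:u(x)\in K_-\},\qquad x_+=\inf\{x>x_-:u(x)\in K_+\},$$
with $-\infty\le x_-<x_+\le\infty$. We have $V(u(x))>c$ on $(x_-,x_+)$. By minimality, $u$ is independent of $x$ on each complementary half-line. Extend $u|_{(x_-,x_+)}$ to a function $\tilde u$ on $S$ by repeated even reflection at the finite endpoints.

**Proposition 6.** The function $\tilde u$ is a weak solution in $S$. Its flow force is $c$, that is,
$$V(\tilde u(x))-\|\tilde u_x(x)\|^2=c\quad\text{for a.e. }x. \tag{8}$$

Up to an additive constant, the left side of (8) is twice the horizontal momentum flux.

*Proof.* Stretching a bounded interval $I\subset(x_-,x_+)$ gives $\int_I\|u_x\|^2=\int_I(V-c)$, as in [2]. This proves (8).

Consider the variations $u_\tau=(1+\tau\zeta)u$ and $u_\tau=u\circ(\mathrm{id}+\tau Y)$, with $\chi=\chi_u$ kept fixed in the first case and transported in the second. Then
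$$\mathcal E(\tau)=\iint|\nabla u_\tau|^2+Q\chi_\tau$$
is differentiable, where we integrate over a bounded range of $x$ in $(x_-,x_+)$ containing the variation. The equations $\mathcal E'(0)=0$ are (5). Replacing $\chi_\tau$ by $\chi_{u_\tau}$ can only lower $\mathcal E$.

Suppose first that the variation is supported in $x_-<x<x_+$. Then $u_\tau(x)\to u(x)$ in $L^2$, uniformly in $x$. The varied sections avoid the compact set $K_-\cup K_+$ for small $\tau$, so $\mathcal E'(0)=0$.

Next let $x_+<\infty$. Allow the support to meet the line $x=x_+$, and take $Y=(0,\zeta)$. Both variations now act on each section separately, and
$$|V(u_\tau(x))-V(u(x))|\le C|\tau|\,(1+|V(u(x))|).$$
On a bounded interval $I\subset(x_-,x_+)$ this gives
$$\int_I\big(c-V(u_\tau)\big)_+\le C|\tau|\,\big|\{x\in I:c<V(u(x))\le c+C|\tau|\}\big|=o(\tau).$$

The varied path ends at $u_\tau(x_+)$. Return it to $u(x_+)$ through the sections $u_{\tau'}(x_+)$, with $\tau'$ running from $\tau$ to $0$ in time $|\tau|^{1/2}$. These sections depend on $\tau'$ in a Lipschitz way in $L^2$, and they satisfy $V\le c+C|\tau|$. The return therefore costs $O(|\tau|^{3/2})$. Minimality gives $\mathcal E(\tau)\ge\mathcal E(0)-o(|\tau|)$, so again $\mathcal E'(0)=0$.

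For a horizontal field vanishing on $x=x_+$, the identity on $\{x<x_+\}$ follows from the interior one. Indeed, cutting the field off near the line keeps its gradient bounded.

These cases cover all test functions and fields that are symmetric under reflection in $x=x_+$. For antisymmetric ones, (5) holds for $\tilde u$ by parity. The same argument applies at $x_-$. ∎

## 5. Existence of bores

**Proposition 7.** Every minimizer $u$ of $J_0$ in $\mathcal A$ is a monotone bore. Its interface is a graph over the open interval between $\lambda$ and $s$.

Since $V_1\ge0$, such a $u$ minimizes $\iint|\nabla u|^2+Q\chi_u$ under compactly supported changes. In particular, it is a weak solution in $S$. Away from $y=y_0$, this is the two-phase functional of Alt, Caffarelli and Friedman [4]. We use three classical facts, stated where $Q>0$. Where $Q<0$ they hold for $-u$ and $-Q$.

- **(F1)** $u$ is superharmonic, because raising $u$ does not increase $Q\chi_u$.
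- **(F2)** There is an absolute constant $\kappa_0>0$ such that, if $0<q\le Q\le3q$ and $u\ge-\kappa_0\sqrt q\,r$ on a disc $B_r$, then $u\ge0$ on $B_{r/2}$ [4, §3].
- **(F3)** The boundary of $\{u<0\}$ is locally a $C^{1,\gamma}$ curve, with $u<0$ on one side and $u\ge0$ on the other.

For variable $Q$, (F3) is obtained as follows. By [4], $u$ is locally Lipschitz, and its blow-ups on $\partial\{u<0\}$ are nonzero minimizers for the frozen coefficient. They are homogeneous by Weiss's formula [20]. In the plane they are therefore the functions $\Psi_{\alpha,\beta,e}$ with $\alpha\ge0$ and $\beta^2-\alpha^2=Q$. Hence $w=-u/\sqrt Q$ is a Lipschitz viscosity solution of
$$\Delta w=f\ \text{ in each phase},\qquad|\nabla w^+|^2-|\nabla w^-|^2=1\ \text{ on }\partial\{w>0\},$$
with $f$ bounded and continuous in each phase. By (F2), its free boundary is flat at small scales. Theorem 1.1 of [11] states that such a flat free boundary is $C^{1,\gamma}$.

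By (F1), on the nonnegative side of this curve either $u\equiv0$ or $u>0$. In the second case Hopf's lemma gives $\alpha>0$, and Lemma 3 applies. Near a zero not on $\partial\{u<0\}$, (F1) gives $u\equiv0$. We conclude:

**(D)** A zero with $Q\ne0$ is regular, unless both $Qu\le0$ near it and $\{u=0\}$ has interior points.

*Proof of Proposition 7.* By (C), the translates of $u$ tend to $v_\pm$ in $H^1_{\rm loc}$ at $\pm\infty$. The profiles $v_\pm$ are strictly ordered on $(0,1)$; call them $\underline v<\overline v$. Reflecting $x$ if necessary, assume that the limit at $-\infty$ is $\overline v$.

**Step 1: monotonicity.** We use the standard identity
$$J_0(\min(u,w))+J_0(\max(u,w))=J_0(u)+J_0(w).$$
For $w=\overline v$ the minimum is admissible, so the maximum has zero action. Thus $u\le\overline v$, and likewise $u\ge\underline v$. So $u>0$ on the top strip $y>\max(\lambda,s)$, and $u<0$ on the bottom strip $y<\min(\lambda,s)$.

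The sets $\{u>0\}$ and $\{u<0\}$ are connected. On any further component, $u$ would be a bounded harmonic function on a subset of a strip with zero boundary values, contradicting the Phragmén–Lindelöf principle.

For $\tau>0$, the identity shows that $w=\max(u,u(\cdot+\tau,\cdot))$ is another minimizer. On each of the two strips all three functions are harmonic, so $w$ equals $u$ or its translate there. The limits at $\pm\infty$ exclude the translate. By unique continuation and connectedness of the phases of $u$ and $w$, we get $w=u$. Hence $u_x\le0$, and the strong maximum principle gives $u_x<0$ in $S\cap\{u\ne0\}$.

**Step 2: the tangent at a regular zero is not horizontal.** Otherwise $u_x=0$ there from both sides. Let $n$ be the normal pointing into $\{u>0\}$. Hopf's lemma gives $\partial_nu_x<0$ on the positive side and $\partial_nu_x>0$ on the negative side. Since $\partial_x|\nabla u|^2=2|\nabla u|\,\partial_nu_x$, the tangential derivative of $|\nabla u^-|^2-|\nabla u^+|^2$ is positive. This contradicts $Q_x=0$.

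**Step 3: zeros off the line $y=y_0$ are regular.** Suppose $\{u=0\}$ has an interior point. We may take its height different from $\lambda,s,y_0$. On that horizontal line the zeros form a compact nondegenerate interval, with $u>0$ to its left and $u<0$ to its right. One endpoint is a limit of points where $Qu>0$, so it is regular by (D). Its tangent is horizontal, contradicting Step 2. Thus the zero set has empty interior, and (D) proves the assertion.

**Step 4: zeros on the line $y=y_0$ are regular.** Move such a zero to the origin, so that $Q=-2y$. If $\bar u$ is the harmonic replacement of $u$ in a disc $B$, minimality gives
$$\int_B|\nabla(u-\bar u)|^2\le\int_B2|y|. \tag{9}$$
So $\Phi(r)=\min_{P\in\mathbb R^2}\int_{B_r}|\nabla u-P|^2$ satisfies $\Phi(\theta r)\le C\theta^4\Phi(r)+Cr^3$. Campanato's iteration gives a vector $P$ with
$$\int_{B_r}|\nabla u-P|^2\le Cr^3 .$$
If $P\ne0$, Lemma 3 applies at small scales with $\alpha=\beta=|P|$, and the zero is regular.

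Suppose $P=0$. By Lemma 2, the functions $u_r=r^{-3/2}u(r\,\cdot)$ are locally bounded in $H^1\cap C^{1/2}$. The identities (5) give the monotonicity formula of Vărvărucă and Weiss [19]:
$$\frac d{dr}\Big[\frac1{r^3}\int_{B_r}(|\nabla u|^2+Q\chi_u)-\frac3{2r^4}\int_{\partial B_r}u^2\Big]=\frac2{r^3}\int_{\partial B_r}\Big(\partial_ru-\frac{3u}{2r}\Big)^2 .$$
The bracket is bounded, so every limit $u_0$ of $u_r$ as $r\to0$ is homogeneous of degree $3/2$. It is nonincreasing in $x$, subharmonic in $y>0$ and superharmonic in $y<0$, and it satisfies (9). It is harmonic where it is nonzero, so each component of $\{u_0\ne0\}$ is a sector of angle $2\pi/3$.

A negative sector is invariant under translation to the right. Its counterclockwise edge therefore has polar angle in $[0,2\pi/3]$. Unless a positive sector begins at this edge, $u_0$ has a concave kink along it. In $y>0$ this contradicts subharmonicity. On $y=0$ it contradicts (9) on small discs centred on the edge: the left side has order radius$^2$, and the right side has order radius$^3$.

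Thus every negative sector is followed immediately by a positive one. By the symmetry $u_0\mapsto-u_0(-X)$, every positive sector is followed immediately by a negative one. Three sectors cannot alternate in sign around a circle. Hence $u_0=0$, that is, $u=o(|X|^{3/2})$.

Let $\Sigma$ be the closed downward sector of opening $3\pi/4$. By (F2), $u\ge0$ near the origin in a slightly wider sector. By (F1) and Step 3, $u>0$ there. Compare $u$ with the positive harmonic function of degree $4/3$ vanishing on $\partial\Sigma$. This gives $u(0,-r)\ge\mathrm{const}\cdot r^{4/3}$ with a positive constant, a contradiction. So $P\neq0$.

**Step 5: conclusion.** All zeros are regular, and $u_x<0$ on both sides at each of them. So there is exactly one zero at each height strictly between $\lambda$ and $s$. There are no others, since a zero at height $\lambda$ or $s$ would have a horizontal tangent. Corollary 4, applied to translates, gives the limits at $\pm\infty$. Hopf's lemma gives $u_y>0$ on the walls. ∎

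## 6. Proof of Theorem A

Existence for $\lambda>\lambda_c$ follows from Lemma 5 and Proposition 7. The remaining assertions come from one identity. It is a version of the Weierstrass calibration by translates of a monotone solution, as in [3].

Let $u$ be any monotone bore, for any $\lambda\ne s$. By the maximum principle and Step 2 above, $u_x\ne0$ in $S$, including from both sides on $\Gamma$. By Hopf's lemma, $u_{xy}\ne0$ on the walls. For $z$ strictly between $v_\lambda(y)$ and $v_s(y)$, let $P(y,z)=(P_1,P_2)$ be the value of $\nabla u$ at the unique point of height $y$ where $u=z$.

**Lemma 8.** A monotone bore has flow force zero. Let $v\in\mathcal X$ be Lipschitz, and smooth near the endpoints. Suppose its values on $(0,1)$, and its slopes at the endpoints, lie strictly between those of $v_\lambda$ and $v_s$. Then
$$V_1(v)=\int_0^1P_1(y,v)^2+\big(P_2(y,v)-v'\big)^2\,dy>0. \tag{10}$$
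Where $v=0$, we take $P$ from the negative side if $\chi_v=1$, and from the positive side otherwise.

*Proof.* The form
$$\omega=(u_y^2-u_x^2+Q1_{u<0})\,dy+2u_xu_y\,dx$$
is closed in each layer. Along $\Gamma$ its two traces are $(Q-|\nabla u^-|^2)\,dy$ and $-|\nabla u^+|^2dy$, which agree by (1). It vanishes along the walls. So its integral is the same over all Lipschitz paths from bottom to top. Letting a vertical path tend to $x=-\infty$ identifies the value as $\int(v_\lambda'^2+Q\chi_{v_\lambda})$. For vertical paths, this says that the flow force is zero.

The equation $u(x(y),y)=v(y)$ defines another such path. It is Lipschitz up to the walls, by the assumption on the slopes and because $u_{xy}\neq0$ there. Along it, $u_x\,dx=(v'-u_y)\,dy$. Hence
$$\omega=\big[v'^2+Q\chi_v-u_x^2-(u_y-v')^2\big]dy,$$
and integration gives (10). ∎

**Nonexistence.** If $\lambda\le\lambda_c$, Lemma 1 gives $\lambda<h_1<h_2<s$ with $V_1(v_{h_1,h_2})\le0$. By (10), no monotone bore exists.

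**Uniqueness.** Let $u,w$ be monotone bores, with $P$ defined from $u$. Changing variables from $x$ to $z$ gives
$$D(u):=\iint_Su_x^2=\iint|P_1|\,dz\,dy=\iint_Sw_x\,P_1(y,w)<\infty .$$
Apply (10) to $v=w(x)$, use $V_1(w(x))=\|w_x\|^2$, and integrate in $x$. This yields
$$\iint_S|\nabla w-P(y,w)|^2=2D(w)-2D(u).$$
Exchanging $u$ and $w$ shows that both sides vanish. Write $w(x,y)=u(x+\varphi(x,y),y)$, with $\varphi$ locally Lipschitz. Then $\nabla w=P(y,w)$ gives $\nabla\varphi=0$. So $w$ is a translate of $u$.

**Overhang.** Let $\lambda_n\downarrow\lambda_c$, and let $u_n$ be the corresponding bores. They decrease in $x$. Their actions are bounded, by comparison with a linear interpolation between the two wells. Let $\hat v_n$ and $\hat v$ be the profiles $v_{h_1^c,h_2^c}$ for the parameters $\lambda_n$ and $\lambda_c$. Fix $y_*\in(s,1)$, and translate so that
$$u_n(0,y_*)=\tfrac12\big(v_{\lambda_n}+\hat v_n\big)(y_*).$$

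By Lemma 2, a subsequence converges locally uniformly in $S$ to a function $u$ that is nonincreasing in $x$. By Fatou's lemma, $\int V_1(u(x))\,dx<\infty$ at the parameter $\lambda_c$. So $u(x)$ converges uniformly to zeros of $V_1$ as $x\to\pm\infty$. By (3) and Lemma 1, these zeros are exactly
$$v_{\lambda_c}>\hat v>v_s .$$
The normalization forces $u(-\infty)=v_{\lambda_c}$ and $u(+\infty)\in\{\hat v,v_s\}$.

Suppose $u(+\infty)=v_s$. In the strip $s<y<1$ the function $u$ is harmonic, $u_x<0$, and $u_n\to u$ locally in $C^1$. For each such $y$, the solution $x_n(y)$ of $u_n(x,y)=\hat v_n(y)$ has a finite limit $x(y)$. By (10) and Fatou's lemma,
$$0=\lim V_1(\hat v_n)\ge\int_s^1u_x(x(y),y)^2\,dy>0,$$
where $V_1(\hat v_n)$ is computed at $\lambda_n$. This is absurd. Hence $u(+\infty)=\hat v$, and so $u\ge\hat v$.

In the strip $h_1^c<y<y_c$, the function $u$ is nonnegative, superharmonic by (F1), and positive far to the left. It is therefore positive throughout this strip. In particular $u(x,y_1)>0$ for every $x$, so $\xi_{\lambda_n}(y_1)\to+\infty$.

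On the other hand, fix a small $r$ such that $[y_2-2r,y_2+2r]\subset(y_c,h_2^c)$. In this band $Q<0$, and $u\to0$ uniformly as $x\to+\infty$. For some fixed large $x_2$ and all large $n$, (F2) applies to $-u_n$ on $B_r(x_2,y_2)$. It gives $u_n(x_2,y_2)\le0$, that is, $\xi_{\lambda_n}(y_2)\le x_2$.

Thus $\xi_{\lambda_n}(y_1)-\xi_{\lambda_n}(y_2)\to\infty$ along a subsequence of every sequence, which proves the stated limit. For $\xi_\lambda(y_2)<x<\xi_\lambda(y_1)$, the signs of the bore at heights $0,y_1,y_2,1$ are $-,+,-,+$. ∎

## 7. Proof of Theorem B

Let $p_n\to(1,0)$. Let $u_n$ minimize $J_{p_n}$, with contact times $x_\pm^n$ and reflected extension $\tilde u_n$. It suffices to prove the conclusions along a subsequence of every such sequence.

**Convergence.** Since $J_{p_n}\le J_0$, we have $J_{p_n}(u_n)\le\min J_0$. By Lemma 5, translates converge weakly to a minimizer $u_*$ of $J_0$. This is the bore of Theorem A.

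Apply lower semicontinuity on an interval $I$ and on its complement. Since the total action does not exceed $J_0(u_*)$,
$$J_{p_n}(u_n;I)\to J_0(u_*;I)\qquad\text{for every interval }I. \tag{11}$$
For bounded $I$, the Dirichlet integral and the term $\iint Q\chi_u$ are separately lower semicontinuous. So (2) and (11) give strong convergence in $H^1_{\rm loc}$. Since $u_*$ is not constant on any half-line, $x^n_\pm\to\pm\infty$.

For $R$ large, (11) also shows that $u_n$ eventually has small action on $|x|>R$. By (C),
$$\tilde u_n(\cdot+x_n,\cdot)\to v_\pm\ \text{ in }H^1_{\rm loc}\qquad\text{whenever }x_n\in[x^n_-,x^n_+]\text{ and }x_n\to\pm\infty .$$
This includes windows that contain a contact line, since there $\tilde u_n$ is obtained from $u_n$ by one reflection.

**Regularity.** By Proposition 6, $\tilde u_n$ is a weak solution across the contact lines. Corollary 4 therefore applies to $\tilde u_n$ and to all the translates above. Hence, for large $n$, all zeros of $\tilde u_n$ are regular, and its gradient is bounded and nowhere zero.

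On $|x|\le R$ the interface is $C^1$ close to that of $u_*$. On the rest of $[x^n_-,x^n_+]$ it is a graph close to $y=\lambda$ on the left and to $y=s$ on the right, with uniform $C^{1,\gamma}$ bounds. So $\tilde u_n$ is a wave with flow force $c_n$.

**Counting contacts.** Fix a large $n$ and omit it. By (4), $W$ is strictly convex on fixed neighbourhoods of $\lambda$ and $s$ when $G$ is near 1.

Suppose $x_+=\infty$. Since $\iint u_x^2<\infty$, the uniform bounds give translates converging to a flat solution $v_h$ with $h$ near $s$. Then $W'(h)=0$, and (8) gives $W(h)=c$. By convexity,
$$c=W(h)\le W(s)=(1-G)(s-\lambda)^2\le0 .$$
This forces $(G,c)=(1,0)$. So $x_+$ is finite in all the cases of Theorem B.

In the same way, if $x_-=-\infty$, every limit of translates towards $-\infty$ is a flat solution $v_h$ with $h$ near $\lambda$. Convexity gives $h=\lambda$, and then $c=0$. Thus for $c>0$ both contact times are finite, and $\tilde u$ is periodic.

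Finally, let $c=0$ and $G>1$. The set $K_-$ is uniformly close to $v_\lambda$, so the zeros of its elements lie near $\lambda$ and below $y_0$. There $A_2$ is strictly increasing, so $U(h_1,h_2)\ge W(h_1)\ge0$, and $U=0$ only at $h_1=h_2=\lambda$. By (3), $K_-=\{v_\lambda\}$.

If $x_-$ were finite, then $\tilde u=v_\lambda$ and $\tilde u_x=0$ on the line $x=x_-$. Unique continuation for harmonic functions would give $\tilde u=v_\lambda$ in a whole strip next to the top wall. This is impossible, because $\tilde u(x_+)$ is close to $v_s$ in $H^1$. So $x_-=-\infty$, and $\tilde u$ is a solitary wave, symmetric about $x=x_+$. ∎
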